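\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{examples}{Examples}[section]
\newtheorem{assumption}{Assumption}[section]

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\dom}{dom}
\newcommand{\at}[1]{[\![#1]\!]}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}

\begin{document}

\title[Hodge Laplacians on carpets and Menger compacta]{Scaling limits of Hodge Laplacians on Sierpinski carpets and Menger compacta}
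\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a Sierpinski carpet or a Menger compactum in $\R^N$, approximated by Lipschitz domains $F_n$. We prove that, in all degrees allowed by the connectivity of $F$, the de Rham complexes of the $F_n$ have a unique limit after a separate renormalization in each degree. The limit is a self-similar Hilbert complex that continues the gradient of the Barlow--Bass Dirichlet form. Every renormalized eigenvalue of $\delta d$ on $k$-forms converges, and the walk dimension in general depends on $k$. We also prove sharp $L_p$-Poincar\'e inequalities for $k$-forms on $F_n$ for all $1<p<\infty$. No maximum principle is used.
\tableofcontents
\end{abstract}
\maketitle

\section{Introduction and setup}\label{S:Intro}

The subject of this paper is the exterior derivative on the Euclidean domains $F_n$ that approximate a Sierpinski carpet or a Menger compactum $F\subset\R^N$. We consider forms of degree at most $D$, where $D$ is determined by the connectivity of $F$. For the Menger compacta it is the topological dimension. We show that there are numbers $s_0\geq s_1\geq\dots\geq s_D>0$ such that, once the squared $L_2$-norm of $k$-forms is divided by $s_k^n$, the de Rham complexes of the $F_n$ have a unique limit
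\begin{equation}\label{E:complex}
L_2(F,\mu)=\cH^0\xrightarrow{\ d\ }\cH^1\xrightarrow{\ d\ }\cdots\xrightarrow{\ d\ }\cH^D .
\end{equation}
In particular, let $k<D$ and let $\lambda_{k,1}(n)\leq\lambda_{k,2}(n)\leq\dots$ be the positive eigenvalues of $\delta d$ on $k$-forms on $F_n$, with absolute boundary conditions. Then for every $j$ the limit
\begin{equation}\label{E:limit}
\lambda_{k,j}=\lim_{n\to\infty}\Big(\frac{s_k}{s_{k+1}}\Big)^n\lambda_{k,j}(n)
\end{equation}
exists, and $\lambda_{k,j}\asymp j^{\,\zeta_k/\dim_HF}$, where $\zeta_k=2+\log_L(s_k/s_{k+1})$ and $L$ is the length scale of $F$. This is Theorem \ref{T:main}. The underlying estimates hold for all $1<p<\infty$. They give the exact order of the effective conductivity of $F_n$ in degree $k$ (Theorem \ref{T:conductivity}) and of the constant in the $L_p$-Poincar\'e inequality for $k$-forms (Theorem \ref{T:poincare}).

Our motivation is the vector analysis of Hinz, R\"ockner and Teplyaev \cite{HRT}. They use the $1$-forms of Cipriani and Sauvageot \cite{CS03} to define a gradient and a divergence for Dirichlet forms, and they solve quasilinear equations on fractals with these operators. That calculus has no curl. Exterior powers of its fibers vanish above the martingale dimension, and where they do not vanish the resulting curl may fail to be closable, \cite{HT18}. Forms of higher degree on graph approximations of gaskets are studied in \cite{ACSY,NZ}, and Laplacians on self-similar CW-complexes in \cite{CGI}. For carpets, \cite{BLS} gives numerical evidence for limits and leaves their existence open. The first arrow in (\ref{E:complex}) turns out to be the gradient of \cite{HRT}. The later spaces are not built from $\cH^1$, and they have scaling exponents of their own. We give examples with $2<\zeta_0<\zeta_1<\dots<\zeta_{D-1}$.

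For functions, that is for $k=0$, our statements are known. Barlow and Bass constructed the diffusion, \cite{BB89,BB99}; see also \cite{KZ}. The resistance estimates are due to them and to McGillivray, \cite{BB90,Mc}. Uniqueness was proved in \cite{BBKT}, and convergence of the full sequence by Cao and Chen, \cite{CC}. Very recently Murugan \cite{Mu} obtained the $p$-Poincar\'e inequality on the graphs approximating any generalized carpet. His paper also describes the resistance estimates for general $p$, due to Kwapisz and to Anttila and Eriksson-Bique. The known proofs of the Poincar\'e inequality, of uniqueness and of convergence rely on truncation, on the comparison principle or on a Harnack inequality. None of these is available for $k\geq1$.

We use linear arguments instead. The correctors of periodic homogenization, \cite{JKO}, serve as harmonic coordinates for $k$-forms. We cut them along the mirrors of the cubic lattice and reassemble the pieces as prescribed by a Whitney form. This extends to all degrees a device used for planar potentials and currents in \cite{BB90}. The main step is to write an exact form, up to a coarse part, as a sum of localized exact forms. Small pieces are regrouped with slowly varying coefficients, which leads to a contracting recursion for the best constant. The role of this step is similar to that of Whitney blending in \cite{EB}, and a different contracting recursion is central to \cite{Mu}. For uniqueness we subtract one limit energy from another, an idea taken from \cite{BBKT}.

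We now fix the setting. Let $N\geq2$, $L\geq3$ and $1\leq D\leq N-1$ be integers. Divide $F_0=[0,1]^N$ into $L^N$ congruent closed cubes. Let $F_1$ be the union of $M<L^N$ of them, and let $\psi_1,\dots,\psi_M$ be the homotheties of ratio $1/L$ onto these cubes. Put $F_{n+1}=\bigcup_l\psi_l(F_n)$ and $F=\bigcap_nF_n$, and let $\mu$ be the normalized Hausdorff measure on $F$. Homology has real coefficients.

\begin{assumption}\label{A:main}\mbox{}
\begin{enumerate}
\item[(i)] $F_1$ is invariant under the symmetries of $F_0$.
\item[(ii)] $F_1$ is the closure of a Lipschitz domain.
\item[(iii)] For every closed face $f$ of $F_0$, of any dimension from $0$ to $N$, the set $F_1\cap f$ is nonempty and its reduced homology vanishes in degrees less than $D$.
\end{enumerate}
\end{assumption}

\begin{examples}\label{Ex:Menger}\mbox{}
\begin{enumerate}
\item[(i)] Let $F_1$ consist of the cubes that meet a $D$-dimensional face of $F_0$. Then $F$ is the $D$-dimensional \emph{Menger compactum} in $\R^N$. Condition (ii) follows from the criterion at the start of Section \ref{S:Whitney}. Condition (iii) holds because $F_1\cap f$ is homotopy equivalent to the $D$-skeleton of $f$.
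\item[(ii)] For $L=3$ and $D=N-1$ only the central cube is removed, and we obtain the standard Sierpinski carpet in $\R^N$.
\end{enumerate}
\end{examples}

Fix $1<p<\infty$ and $q=p/(p-1)$. For $0\leq k\leq D$ the \emph{conductivity in degree $k$} is
\begin{equation}\label{E:sigma}
\sigma_k(n):=\inf\Big\{\int_{F_n}|dx_1\wedge\dots\wedge dx_k+d\beta|^p\,dx:\ \beta\text{ a $\Z^N$-periodic $(k-1)$-form}\Big\}.
\end{equation}
Thus $\sigma_0(n)$ is the volume of $F_n$, and by reflection $\sigma_1(n)$ is the conductance between opposite faces.

Section \ref{S:Whitney} collects discrete tools, and Section \ref{S:correctors} introduces the correctors. The uniform estimates are proved in Section \ref{S:atoms}. For $p=2$ the limit complex is constructed in Section \ref{S:spaces} and shown to be unique in Section \ref{S:unique}. Section \ref{S:appl} relates it to \cite{HRT} and to Maxwell's equations. Constants $C$ depend only on $F_1$ and $p$, and any further dependence is shown by a subscript.

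\section{Polycubes, Whitney forms and linking numbers}\label{S:Whitney}

A \emph{polycube} is a nonempty union $X$ of closed unit lattice cubes in a torus $(\R/R\Z)^N$, $R\geq5$, that is \emph{monotone} at every lattice point $v$. This means that there are signs $\epsilon_1,\dots,\epsilon_N$ such that, among the $2^N$ cubes containing $v$, a step in a direction $\epsilon_ie_i$ never leads out of $X$. Monotonicity is equivalent to $X$ being Lipschitz, since both say that near $v$ the set $X$ is mapped into itself by small translations in an open cone of directions. Bounded subsets of $\R^N$ are placed in a large torus.

Let $X_n$ be obtained by replacing each cube of $X$ by a translate of $F_n$. Then $LX_1$ is a polycube. Indeed, at a point of $L^{-1}\Z^N$ the pattern of $X_1$ is the product of a pattern of $X$ in the integer coordinates and a pattern of $F_1$ in the others. Hence $Y=L^mX_m$ is a polycube for every $m$, and $Y_n=L^mX_{n+m}$. \emph{All constants below are independent of $X$.}

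A \emph{$k$-form} on $X_n$ is an element of $L_p(X_n,\Lambda^k)$, and a \emph{$k$-current} is an element of $L_q(X_n,\Lambda^k)$, extended by zero. We write $|\omega|$ and $|J|$ for their norms and $(\omega,J)$ for the pairing. The operator $d$ has its maximal domain, and $\delta$ is its adjoint. A current is a \emph{cycle} if it lies in the kernel of $\delta$, and a \emph{boundary} if it lies in the range. We use three standard facts on Lipschitz domains, see \cite{GMM,MMS}. Smooth forms are dense in $\dom d$, so $\delta$ is the distributional codifferential on the whole torus. Forms in $\dom d$ extend to the torus, boundedly in the graph norm, by local reflection. Finally, the cohomology of $d$ is the singular cohomology. In particular $d$ has closed range.

Simplicial cochains and chains carry the $\ell_p$- and the $\ell_q$-norm, also written $|\cdot|$, and the differentials $d$ and $\partial$. For an exact form $\omega=d\alpha$ and a boundary $J$ we define the \emph{linking number}
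\[\lk(\omega,J):=(\alpha,J),\]
which does not depend on the choice of $\alpha$. Let $|\omega|_-$ and $|J|_-$ be the least norms of a preimage under $d$ and $\delta$, respectively. By duality,
\[|\omega|_-=\sup_{|J|\leq1}\lk(\omega,J),\qquad |J|_-=\sup_{|\omega|\leq1}\lk(\omega,J).\]
The same notation is used for simplicial coboundaries and boundaries.

The \emph{walls} $\{x_i\in\frac12\Z\}$ and $\{x_i\pm x_l\in\Z\}$, $i\neq l$, cut $\R^N$ into simplices, called \emph{chambers}. They form the barycentric subdivision of the cubic lattice, and we triangulate all polycubes in this way. The group $W$ of isometries preserving $\Z^N$ contains the reflections in the walls and acts simply transitively on the chambers.

Let $w$ be the Whitney map from cochains on $X$ to forms, \cite{Wh}. It commutes with $d$. Whitney forms are affine on each chamber, their tangential parts are continuous across walls, and they include the constant forms. On a single chamber a Whitney form is closed if and only if it is constant.

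We need a similar map for chains. A \emph{Whitney current} on $X$ is the Hodge star of a Whitney form on the torus that vanishes outside $X$. By Lefschetz duality the Whitney currents compute the homology of $X$. For a simplex $\tau$ let $X(\tau)$ be the union of the cubes of $X$ that meet the smallest lattice face containing $\tau$. This is a polycube, and it retracts onto that face, so it is contractible. For a vertex $\tau$ let $c\tau$ be the Whitney current on $X(\tau)$ with integral $1$ and least $L_2$-norm. For higher simplices let $c\tau$ be the Whitney current on $X(\tau)$ of least $L_2$-norm with $\delta c\tau=c\partial\tau$. Then $c$ is a chain map, and $c\tau$ depends only on the pair $(X(\tau),\tau)$, equivariantly under $W$.

We will use the acyclic carrier theorem, \cite[\S13]{Mun}. If the carriers are acyclic only in degrees less than $D$, its proof still gives chain maps in degrees at most $D$ and homotopies in degrees less than $D$. Our carriers have finitely many shapes, so fillings of least norm give operators with uniformly bounded norm and range. Here an operator has \emph{range} $r$ if it enlarges supports by at most $r$.

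\begin{lemma}\label{L:Whitney}
On every polycube the following hold.
\begin{enumerate}
\item[(i)] $c^*w-1=dK+Kd$ with an operator $K$ of bounded norm and range.
\item[(ii)] Every exact form can be written $\omega=wa+d\beta$, where $a$ is a coboundary and $|a|+|\beta|\leq C|\omega|$.
\item[(iii)] $|\lk(\omega,J)-\lk(c^*\omega,w^*J)|\leq C|\omega||J|$ for exact forms $\omega$ and boundaries $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chain maps $w^*c$ and $1$ preserve the augmentation and are carried by $\tau\mapsto X(\tau)$. This gives (i).

For (ii) use the \v{C}ech--de Rham complex of the cover by open vertex stars, \cite[\S\S8--9]{BT}. The intersections of these stars are bi-Lipschitz balls of finitely many shapes. Repeated use of the Poincar\'e lemma on them shows that $\omega$ differs from a cocycle of constants by the total differential of an element of graph norm at most $C|\omega|$. Now apply the collating map \cite[Proposition 9.5]{BT} for the barycentric partition of unity. It is bounded in graph norms, it fixes global forms, and on cocycles of constants it is $\pm w$. We obtain the decomposition with a cocycle $a$. Applying $c^*$ and (i) shows that $a$ is a coboundary.

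It suffices to check (iii) for the two summands in (ii). For $d\beta$ both terms are at most $C|\beta||J|$. For $wa$ their difference is $\pm(Ka,w^*J)$.
\end{proof}

The next lemma is the only place where Assumption \ref{A:main} (iii) is used.

\begin{lemma}\label{L:extension}\mbox{}
\begin{enumerate}
\item[(i)] $X_n$ contains the $D$-skeleton of the cubical complex $X$, and $H_k(X_n)\to H_k(X)$ is injective for $k<D$.
\item[(ii)] An exact form $\omega$ of degree at most $D$ on $X_n$ has an exact extension to $X$ of norm at most $C_n|\omega|$.
\item[(iii)] If a current $J$ of degree less than $D$ on $X_n$ is a boundary in $X$, then it is a boundary in $X_n$. The values of $|J|_-$ in $X$ and in $X_n$ differ by a factor of at most $C_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By iteration we may take $n=1$. Let $f$ be a face of $F_0$ of dimension at most $D$ with $\partial f\subset F_1$. The cycle $\partial f$ bounds in $F_1\cap f$, so $f\subset F_1$. Induction on the dimension gives the first claim.

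Put $Y=LX_1$. To a simplex of $LX$ assign the carrier $Y\cap Lf$, where $f$ is the smallest face of $X$ such that $Lf$ contains the simplex. We obtain a bounded chain map $r$ from the chains of $LX$ of degree at most $D$ to the chains of $Y$, equal to the identity on the latter. This proves (i). For (ii) write $\omega=wa+d\beta$ on $Y$, extend $a$ by $r^*a$, and extend $\beta$ in the graph norm. The first statement of (iii) follows from (i), and the second from (ii) by duality.
\end{proof}

From now on exact forms and coboundaries have degree in $\{1,\dots,D\}$, and boundaries have degree in $\{0,\dots,D-1\}$.

\section{Correctors and conductivities}\label{S:correctors}

Let $0\leq k\leq D$. A \emph{corrector} of level $n$ is a $W$-equivariant linear map $h$ from $\Lambda^k$ to $k$-forms on $F_n+\Z^N$ such that $h(\xi)=\xi+d\beta(\xi)$ with $\beta(\xi)$ periodic. A \emph{dual corrector} is a $W$-equivariant linear map $j$ such that $j(\xi)$ is a cycle on $F_n+\Z^N$ with integral $\xi$ over $F_0$. Then $j(\xi)=\xi+\delta\gamma(\xi)$ on $\R^N$ with $\gamma(\xi)$ periodic. We extend $\beta$, and with it $h$, to $\R^N$. By averaging over the finite group $W/\Z^N$ we make $\beta$ and $\gamma$ linear and equivariant.

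For a form $u$ that is smooth on each chamber, let $h\cdot u$ be the form $x\mapsto h(u(x))(x)$, and define $j\cdot u$, $\beta\cdot u$ and $\gamma\cdot u$ in the same way. Let $\overline u$ be the mean of $u$ on each chamber. For a cochain $a$ and a chain $z$ on $X$ put
\[\Phi a:=h\cdot\overline{wa},\qquad \Psi z:=j\cdot\overline{cz}.\]
These are a form and a current on $X_n$. The operators $\Phi$ and $\Psi$ have bounded range. Their norms are at most $C$ times the largest norm of the $h(dx_I)$, respectively the $j(dx_I)$, on $F_n$.

\begin{lemma}\label{L:glue}
There are operators $E$ and $E'$ of bounded range, with norms depending on the correctors but not on $X$, such that on $X$
\begin{equation}\label{E:glue}
\Phi a=wa+d(\beta\cdot wa)+E\,da,\qquad \Psi z=cz+\delta(\gamma\cdot cz)+E'\,\partial z .
\end{equation}
\end{lemma}

\begin{proof}
Let $u=wa=\sum_Iu_Idx_I$. We claim that $\beta\cdot u\in\dom d$, so that its differential can be computed chamber by chamber. By radial mollification we may assume that $\beta$ is smooth. At a point of a wall with reflection $g$, the jump $\eta$ of $u$ has no tangential part, so $g^*\eta=-\eta$. Therefore $g^*\beta(\eta)=-\beta(\eta)$, and the jump $\beta(\eta)$ of $\beta\cdot u$ has no tangential part either. This proves the claim. On a chamber,
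\[h\cdot\overline u=u+d(\beta\cdot u)-\sum_Idu_I\wedge\beta(dx_I)-h\cdot(u-\overline u).\]
The last two terms vanish when $u$ is constant, so they are linear functions of $du$.

For $u=cz$ the jumps have no normal part and are fixed by $g$. Hence the jumps of $\gamma\cdot u$ have no normal part, and the same computation applies.
\end{proof}

Taking adjoints we obtain, for closed forms $\omega$ on $X$ and cycles $J$ on $X_n$,
\begin{equation}\label{E:adjoint}
\Psi^*\omega=c^*\omega+dE'^*\omega,\qquad \Phi^*J=w^*J+\partial E^*J .
\end{equation}
By (\ref{E:glue}), (\ref{E:adjoint}) and Lemma \ref{L:extension}, the operators $\Phi$ and $\Psi^*$ act between coboundaries and exact forms on $X_n$, and $\Psi$ and $\Phi^*$ preserve cycles and boundaries. A constant form $\xi$ is a closed Whitney form. So Lemma \ref{L:Whitney} (i) also gives
\begin{equation}\label{E:class}
\Phi\Psi^*(\xi+\text{exact form})=\xi+\text{exact form},
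\end{equation}
even if $\Phi$ and $\Psi$ have different levels.

We have $\sigma_k(n)>0$, because $F_n$ contains the box $[0,1]^k\times[0,L^{-n}]^{N-k}$, which carries a periodic cycle with nonzero integral. Let $h(dx_I)$ be the form $dx_I+d\beta$ of least norm on $F_n$. It is unique, and $W$ permutes the forms $\pm dx_I$, so the linear extension $h$ is a corrector. By the Euler--Lagrange equation,
\[j(dx_I)(x):=\sigma_k(n)^{-1}|h(dx_I)(x)|^{p-2}h(dx_I)(x)\]
is a cycle. Its pairing with $dx_I$ is $1$, and a coordinate reflection shows that its pairing with any other $dx_{I'}$ vanishes. So it defines a dual corrector. The norms of $h(dx_I)$ and $j(dx_I)$ are $\sigma_k(n)^{1/p}$ and $\sigma_k(n)^{-1/p}$. We call these correctors \emph{optimal}. From now on $\Phi$ and $\Psi$, or $\Phi_{X,n}$ and $\Psi_{X,n}$, denote the operators built from them, unless stated otherwise.

\begin{theorem}\label{T:conductivity}
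There are numbers $ML^{-N}=s_0\geq s_1\geq\dots\geq s_D>0$, depending on $p$, such that $C^{-1}s_k^n\leq\sigma_k(n)\leq Cs_k^n$ for all $n$.
\end{theorem}

\begin{proof}
Let $X$ be a whole torus, $Y=L^mX_m$ and $\xi=dx_I$. Regard the optimal $h(\xi)$ and $j(\xi)$ of level $m$ as a form and a cycle on $Y$, keeping their pointwise values. By (\ref{E:class}) the form $\Phi_{Y,n}\Psi_{Y,0}^*h(\xi)$ lies in the class of $\xi$. Its $p$-energy per unit volume is at most $C\sigma_k(n)\sigma_k(m)$, whence $\sigma_k(n+m)\leq C\sigma_k(n)\sigma_k(m)$. Again by (\ref{E:class}), the cycle $\Psi_{Y,n}\Phi_{Y,0}^*j(\xi)$ has the same pairing with $\xi$ as $j(\xi)$. Pairing it with the optimal corrector of level $n+m$ gives
\[1\leq C\sigma_k(n+m)^{1/p}\sigma_k(n)^{-1/p}\sigma_k(m)^{-1/p}.\]
Fekete's lemma now yields $s_k$. Exterior multiplication of a competitor in (\ref{E:sigma}) by $dx_{k+1}$ shows $\sigma_{k+1}(n)\leq\sigma_k(n)$.
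\end{proof}

We normalize the norms of $k$-forms and $k$-currents on $X_n$ by
\[\|\omega\|:=s_k^{-n/p}|\omega|,\qquad\|J\|:=s_k^{n/p}|J|,\]
and let $\|\cdot\|_-$ be the least normalized norm of a preimage. A corrector or dual corrector is \emph{$B$-bounded} if its values on the $dx_I$ have normalized norm at most $B$ on $F_n$. The optimal ones are $C$-bounded.

For $Y=L^mX_m$ we identify forms on $X_{n+m}$ and on $Y_n$ by pullback, and currents by the adjoint map. Pairings and linking numbers do not change. With $\rho_k:=L^{kp-N}/s_k$ we have
\[\|\omega\|_X=\rho_k^{m/p}\|\omega\|_Y,\qquad\|J\|_X=\rho_k^{-m/p}\|J\|_Y.\]
If $\omega$ has degree $k+1$ and $J$ has degree $k$, it follows that
\begin{equation}\label{E:theta}
\|\omega\|_Y\|J\|_Y=\theta^m\|\omega\|_X\|J\|_X,\qquad\theta=\theta_k:=(\rho_k/\rho_{k+1})^{1/p}\leq L^{-1}.
\end{equation}

The operators in Lemma \ref{L:glue} are not bounded uniformly in $n$. The following lemma gains uniformity from finite dimensionality.

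\begin{lemma}\label{L:finite}
Let $m\geq0$ and $Y=L^mX_m$. For all $n$, all coboundaries $a$ and all boundaries $z$ on $X$,
\[|\Psi_{Y,n}^*\Phi_{X,n+m}a-c_Y^*\Phi_{X,m}a|_-\leq C_m|a|,\qquad|\Phi_{Y,n}^*\Psi_{X,n+m}z-w_Y^*\Psi_{X,m}z|_-\leq C_m|z|.\]
The correctors of levels $n$ and $n+m$ may be replaced by $B$-bounded ones, with constants $C_{m,B}$. In particular, for $B$-bounded correctors of one level,
\begin{equation}\label{E:inverse}
|\Psi^*\Phi a-a|_-\leq C_B|a|,\qquad|\Phi^*\Psi z-z|_-\leq C_B|z|.
\end{equation}
\end{lemma}

\begin{proof}
First we allow the constants to depend on the correctors, though not on $X$. By (\ref{E:adjoint}) we may then replace $\Psi^*_{Y,n}$ by $c_Y^*$ and $\Phi_{Y,n}^*$ by $w_Y^*$. By (\ref{E:glue}), the differences $\Phi_{X,n+m}a-\Phi_{X,m}a$ and $\Psi_{X,n+m}z-\Psi_{X,m}z$ have preimages on $X$ of norm $O(|a|)$ and $O(|z|)$. The same holds on $X_m$, by restriction and by Lemma \ref{L:extension} (iii). So both inequalities hold with some finite constant.

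The first inequality says that for all chains $y$ on $Y$,
\[|(\Phi_{X,n+m}a,\Psi_{Y,n}y)-(\Phi_{X,m}a,c_Yy)|\leq C_m|a||\partial y|.\]
The expression on the left is a sum over the chambers $\Delta$ of $X$. Move each $\Delta$ to a fixed chamber by $W$. By equivariance the sum becomes $\sum_\Delta b(wa|_\Delta,c_Yy|_\Delta)$ with a single bilinear form $b$. This form lies in a finite-dimensional space that depends only on $m$. By H\"older's inequality its norm is at most $C_mB^2$, because the factors $s_k^{n/p}$ and $s_k^{-n/p}$ cancel.

For an arbitrary $b$ in this space let $\nu(b)\in[0,\infty]$ be the best constant in
\[\Big|\sum_\Delta b(wa|_\Delta,c_Yy|_\Delta)\Big|\leq\nu(b)|a||\partial y|,\]
taken over all $X$, $a$ and $y$. The set $\{\nu<\infty\}$ is a linear subspace and $\nu$ is a seminorm on it. So on this subspace $\nu$ is at most $C_m$ times the norm. Our $b$ belongs to the subspace by the first paragraph, and the first inequality follows. For the second apply the same argument to the bilinear form in $cz|_\Delta$ and $w_Ya'|_\Delta$, where $a'$ is a cochain on $Y$.

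Finally $\Phi_{X,0}a=wa$ and $\Psi_{X,0}z=cz$. So the case $m=0$ and Lemma \ref{L:Whitney} (i) give (\ref{E:inverse}).
\end{proof}

\section{Atoms and Poincar\'e inequalities}\label{S:atoms}

Our main estimate says that linking numbers on $X_n$ can be computed on the simplicial complex $X$, up to an error that is uniform in $n$.

\begin{theorem}\label{T:linking}
For all $X$ and $n$, all exact $(k+1)$-forms $\omega$ and all $k$-boundaries $J$ on $X_n$,
\begin{equation}\label{E:linking}
|\lk(\omega,J)-\lk(\Psi^*\omega,\Phi^*J)|\leq C\|\omega\|\|J\|.
\end{equation}
\end{theorem}

Let $\Lambda_n$ be the best constant in (\ref{E:linking}) for given $n$ and all $X$. It is finite: extend $\omega$ by Lemma \ref{L:extension} (ii), apply Lemma \ref{L:Whitney} (iii) on $X$, and use (\ref{E:adjoint}). Applying this inequality to $\omega-\Phi\Psi^*\omega$ and to $J-\Psi\Phi^*J$, and using (\ref{E:inverse}), we obtain
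\begin{equation}\label{E:qualitative}
\|\omega-\Phi\Psi^*\omega\|_-\leq C_n\|\omega\|,\qquad\|J-\Psi\Phi^*J\|_-\leq C_n\|J\|.
\end{equation}

An \emph{atom} at a lattice point $v$ is a form $d\beta$ on $X_n$ such that $\beta$ vanishes outside $v+[-2,2]^N$. No bound on $\beta$ is required. For an exact form put
\[\at{\omega}:=\inf\Big\{\Big(\sum_v\|\omega_v\|^p\Big)^{1/p}:\ \omega=\sum_v\omega_v,\ \omega_v\text{ an atom at }v\Big\}.\]
For boundaries $J$ define $\at J$ in the same way, with $\delta$ and $q$. Each statement about exact forms has a \emph{dual statement} about boundaries, obtained by exchanging $\Phi$ with $\Psi$, $w$ with $c$, and $p$ with $q$.

\begin{lemma}\label{L:atoms}
The following statements and their duals hold.
\begin{enumerate}
\item[(i)] $C^{-1}\|\omega\|\leq\at\omega\leq C_n(\|\omega\|+\|\omega\|_-)$.
\item[(ii)] For $B$-bounded correctors, $\at{\Phi a}\leq C_B|a|_-$ and $|\Psi^*\omega|_-\leq C_B\at\omega$.
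\item[(iii)] Let $m\geq1$ and $Y=L^mX_m$, and let $\varrho$ be the constant ratio $\|\cdot\|_X/\|\cdot\|_Y$. Then
\[\at\omega_X\leq C\|\omega\|_X+CL^{-m}\varrho\,\at\omega_Y .\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\chi_v)_v$ be the multilinear partition of unity of the lattice. For (i) use bounded overlap and $d\alpha=\sum_vd(\chi_v\alpha)$.

For (ii) let $\tau$ be a simplex. By (\ref{E:glue}), $\Phi\,d\mathbf 1_\tau=d(w\mathbf 1_\tau+\beta\cdot w\,d\mathbf 1_\tau)$ is an atom. The current $\Psi\partial\tau=\delta(c\tau+\gamma\cdot c\partial\tau)$ is a boundary in $X(\tau)$, hence in $X(\tau)_n$, so it is an atom too. These atoms have norm at most $C_B$, which gives the first inequality and its dual. Now let $d\alpha$ be an atom at $v$, and extend $\alpha$ to $X$ with support near $v$. By (\ref{E:adjoint}), $\Psi^*d\alpha$ is the coboundary of a cochain supported within a fixed distance of $v$. There are only finitely many configurations of $X$ within that distance. So this cochain can be chosen with norm at most $C|\Psi^*d\alpha|\leq C_B\|d\alpha\|$, and we can sum over $v$. The dual statement follows in the same way from the second identity in (\ref{E:adjoint}).

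For (iii) let $\omega=\sum_y\omega_y$ with atoms of $Y$, located at points $y\in L^{-m}\Z^N$. The forms $\Omega_v=\sum_y\chi_v(y)\omega_y$ are atoms of $X$ and add up to $\omega$. Moreover
\[\Omega_v=\chi_v\omega+\sum_y(\chi_v(y)-\chi_v)\omega_y,\]
and $|\chi_v(y)-\chi_v(x)|\leq CL^{-m}$ on the support of $\omega_y$. Bounded overlap gives the claim. The proof for currents is the same.
\end{proof}

\begin{proposition}\label{P:atoms}
For all $X$ and $n$, all exact forms $\omega$ and all boundaries $J$ on $X_n$,
\[\at{\omega-\Phi\Psi^*\omega}\leq C\|\omega\|,\qquad\at{J-\Psi\Phi^*J}\leq C\|J\|.\]
\end{proposition}

\begin{proof}
Let $A_n$ be the best constant in the first inequality for given $n$ and all $X$. It is finite by (\ref{E:qualitative}) and Lemma \ref{L:atoms} (i). Let $m\geq1$ and $Y=L^mX_m$, and let $\omega$ be exact on $X_{n+m}$ with $\|\omega\|_X=1$. Put
\begin{equation}\label{E:twostep}
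a_1=\Psi_{Y,n}^*\omega,\qquad\omega_1=w_Ya_1,\qquad a=\Psi_{X,m}^*\omega_1,\qquad\omega'=\omega-\Phi_{X,n+m}a.
\end{equation}
Here $\omega_1$ is an exact form on $X_m$. The ratio $\varrho$ does not depend on $n$, so $\|\omega_1\|_X$, $|a|$ and $\|\omega'\|_X$ are bounded independently of $m$ and $n$. We have
\[\Psi_{Y,n}^*\omega'=(a_1-c_Y^*w_Ya_1)+c_Y^*(\omega_1-\Phi_{X,m}a)+(c_Y^*\Phi_{X,m}a-\Psi_{Y,n}^*\Phi_{X,n+m}a).\]
We estimate the three terms by Lemma \ref{L:Whitney} (i), by (\ref{E:qualitative}) at level $m$, and by Lemma \ref{L:finite}. This gives $|\Psi_{Y,n}^*\omega'|_-\leq C_m$. By the definition of $A_n$ and Lemma \ref{L:atoms} (ii), $\at{\omega'}_Y\leq A_n\|\omega'\|_Y+C_m$. Lemma \ref{L:atoms} (iii) now yields
\begin{equation}\label{E:recursion}
\at{\omega'}_X\leq C_m+CL^{-m}A_n.
\end{equation}
With the operators of level $n+m$ on $X$,
\[\omega-\Phi\Psi^*\omega=\omega'-\Phi\Psi^*\omega'+\Phi(a-\Psi^*\Phi a).\]
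So Lemma \ref{L:atoms} (ii) and (\ref{E:inverse}) give $A_{n+m}\leq C_m+CL^{-m}A_n$. Fix $m$ such that $CL^{-m}\leq\frac12$. Then the $A_n$ are bounded. Every statement used here has been proved together with its dual, so the second inequality follows in the same way.
\end{proof}

We prove Theorem \ref{T:linking}.

\begin{proof}
Let $\omega$ and $J$ live on $X_{n+1}$ and have norm one. Use (\ref{E:twostep}) with $m=1$, and the dual objects $z_1=\Phi_{Y,n}^*J$, $J_1=c_Yz_1$ and $z=\Phi_{X,1}^*J_1$. By (\ref{E:theta}),
\[|\lk(\omega,J)-\lk(a_1,z_1)|\leq\theta\Lambda_n.\]
Lemma \ref{L:Whitney} (i) and $\Lambda_1<\infty$ show that the numbers $\lk(a_1,z_1)$, $\lk(\omega_1,J_1)$ and $\lk(a,z)$ differ by at most $C$. At level $n+1$ on $X$ we have $\Psi^*\omega-a=\Psi^*\omega'+(\Psi^*\Phi a-a)$. By (\ref{E:recursion}), Lemma \ref{L:atoms} (ii) and (\ref{E:inverse}) it follows that $|\Psi^*\omega-a|_-\leq C$. Dually $|\Phi^*J-z|_-\leq C$. So $\lk(a,z)$ and $\lk(\Psi^*\omega,\Phi^*J)$ differ by at most $C$ as well. Altogether $\Lambda_{n+1}\leq C+\theta\Lambda_n$, and $\theta<1$.
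\end{proof}

\begin{corollary}\label{C:norms}
For exact forms, and dually for boundaries,
\begin{equation}\label{E:equivalent}
\at\omega\asymp\|\omega\|+|\Psi^*\omega|_-\asymp\|\omega\|+\|\omega\|_-
\end{equation}
uniformly in $X$ and $n$. If $\widetilde\Phi$ and $\widetilde\Psi$ are built from $B$-bounded correctors, then
\begin{equation}\label{E:approx}
\|\omega-\widetilde\Phi\widetilde\Psi^*\omega\|_-\leq C_B\|\omega\|.
\end{equation}
\end{corollary}

\begin{proof}
The first equivalence follows from Proposition \ref{P:atoms} and Lemma \ref{L:atoms}. Theorem \ref{T:linking} bounds $\|\omega\|_-$ by the middle expression. For the converse apply it to $J=\Psi z$ and use (\ref{E:inverse}).

Put $a=\Psi^*\omega$ and $\tilde a=\widetilde\Psi^*\omega$. Then $\tilde a-a=\widetilde\Psi^*(\omega-\Phi a)+(\widetilde\Psi^*\Phi a-a)$, so $|\tilde a-a|_-\leq C_B\|\omega\|$. The same bound follows for $\Psi^*(\omega-\widetilde\Phi\tilde a)=(a-\tilde a)+(\tilde a-\Psi^*\widetilde\Phi\tilde a)$. Now (\ref{E:equivalent}) gives (\ref{E:approx}).
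\end{proof}

\begin{theorem}\label{T:poincare}
Let $0\leq k<D$ and $1<p<\infty$. For every $n$ and every $k$-form $\alpha\in\dom d$ on $F_n$,
\[\inf_{d\eta=0}\int_{F_n}|\alpha-\eta|^p\,dx\leq C\Big(\frac{s_k}{s_{k+1}}\Big)^n\int_{F_n}|d\alpha|^p\,dx,\]
and the best constant is at least $C^{-1}(s_k/s_{k+1})^n$. For $p=2$ and $1\leq j\leq C^{-1}M^n$,
\begin{equation}\label{E:Weyl}
(s_k/s_{k+1})^n\lambda_{k,j}(n)\asymp j^{\,\zeta_k/\dim_HF}.
\end{equation}
\end{theorem}

\begin{proof}
On the finite complex $X=F_0$ we have $|a|_-\leq C|a|$. So (\ref{E:equivalent}) gives $\|\omega\|_-\leq C\|\omega\|$, which is the stated inequality.

For the lower bounds we construct linked pairs. There is a smooth compactly supported $k$-form on $\R^N$ that is closed near the boundary of a unit $(k+1)$-face and has integral $1$ over this boundary. Let $m_0\leq m\leq n$ and $Y=L^mF_m$. Every cube of side $L^{m_0}$ in $L^mF_{m-m_0}$ has its $(k+1)$-faces in $Y$. Let $z$ be the boundary of such a face, and let $a$ be the cochain obtained by integrating the rescaled form over simplices. Then $(a,z)=1$. We fix $m_0$ so large that $w\,da$ vanishes on the support of $cz$, and $K\,da$ vanishes on the support of $z$. By (\ref{E:glue}),
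\[\lk(\Phi\,da,\Psi z)=(wa+\beta\cdot w\,da,\Psi z)=(wa,cz+\delta(\gamma\cdot cz))=(c^*wa,z)=1 .\]
Both $\Phi\,da$ and $\Psi z$ have norm at most $C$ on $Y_{n-m}$. Taking $m=m_0$ proves sharpness; the cases $n<m_0$ are trivial.

Let $p=2$, and let $G_n$ map an exact $(k+1)$-form on $F_n$ to its primitive of least norm. In normalized norms the singular values of $G_n$ are the left sides of (\ref{E:Weyl}) to the power $-1/2$. We can choose $C^{-1}M^m$ of the above pairs so far apart that the primitives and cycles of different pairs have disjoint supports. By (\ref{E:theta}), at least $C^{-1}M^m$ singular values are therefore at least $C^{-1}\theta^m$. On the other hand, Theorem \ref{T:linking} on $Y$ shows that $G_n$ is within $C\theta^m$ of an operator of rank at most $CM^m$. Since $\theta^{-2}=L^{\zeta_k}$ and $M=L^{\dim_HF}$, this proves (\ref{E:Weyl}).
\end{proof}

\section{The spaces $\cH^k$ and the exterior derivative}\label{S:spaces}

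From now on $p=2$, and currents are identified with forms by the normalized scalar product. The optimal dual corrector is then a multiple of the optimal corrector.

Fix a free ultrafilter and a sequence $n_i\to\infty$. For a polycube $X$ let $\cL=\cL^k(X)$ be the ultraproduct of the normalized spaces of $k$-forms on $X_{n_i}$. This is the Hilbert space of bounded sequences, modulo those whose norm tends to zero along the ultrafilter. Bounded sequences of operators act on it, and so do bounded functions. Let $\cB\subset\cZ$ be the ultraproducts of the exact and of the closed forms. Then $\cZ^\perp$ is the ultraproduct of the boundaries.

For $k<D$ the primitives of least norm define an operator $G:\cB^{k+1}\to(\cZ^k)^\perp$ with $\langle G\omega,J\rangle=\lk(\omega,J)$. Put
\[\cN:=\ker G\subset\cB,\qquad\cN_*:=\ker G^*\subset\cZ^\perp .\]
These spaces record oscillations on vanishing scales, which we want to discard.

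An \emph{$m$-cell} is a cube of side $L^{-m}$ of $X_m$. Walls and chambers of level $m$ are the images of the usual ones under $x\mapsto L^{-m}x$. Let $h_m(\xi)\in\cL$, $\Phi_m$ and $\Psi_m$ be given by the optimal correctors of levels $n_i-m$ on the polycube $L^mX_m$. The operators $\Phi_m\Psi_m^*$ are uniformly bounded, have finite rank, and have range $CL^{-m}$. Hence their commutators with a Lipschitz function tend to zero in norm. The same holds for operators $\widetilde\Phi_m\widetilde\Psi_m^*$ built from $B$-bounded correctors. By (\ref{E:approx}) and (\ref{E:theta}),
\begin{equation}\label{E:weak}
\|G(\omega-\widetilde\Phi_m\widetilde\Psi_m^*\omega)\|\leq C_B\theta^m\|\omega\|,\qquad\omega\in\cB.
\end{equation}

We define $\cH=\cH^k(X)$ as the closed span of the \emph{generators} $\chi h_m(\xi)$, where $m\geq0$, $\xi\in\Lambda^k$, and $\chi$ is a Lipschitz function supported in the interior of an $m$-cell. It is a separable module over the continuous functions on $\bigcap_nX_n$. Let $P$ be the orthogonal projection onto $\cH$. Since $\mu$ charges no hyperplane, $\cH^0(F_0)=L_2(F,\mu)$.

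\begin{lemma}\label{L:null}
The spaces $\cN$ and $\cN_*$ are orthogonal to $\chi h_m(\xi)$ whenever $\chi$ is Lipschitz and supported in the interior of $X_m$. In particular they are orthogonal to $\cH$.
\end{lemma}

\begin{proof}
Let $\nu\in\cN$. For each $m'$ apply (\ref{E:equivalent}) on $L^{m'}X_{m'}$. Since $G\nu=0$, we can write $\nu=\sum_y\nu_y$ with atoms at the points of $L^{-m'}\Z^N$ and $\sum_y\|\nu_y\|^2\leq C\|\nu\|^2$. Then $\sum_y\chi(y)\nu_y\to\chi\nu$ as $m'\to\infty$. For large $m'$ the atoms in this sum have primitives supported in the interior of $X_m$, where $h_m(\xi)$ is coclosed. Hence $\chi\nu\perp h_m(\xi)$. For $\nu\in\cN_*$ the dual argument shows that $\chi\nu$ is a limit of boundaries, and $h_m(\xi)$ is closed.
\end{proof}

Let $\Sigma_\varepsilon$ denote the $\varepsilon$-neighborhood of a hyperplane $\Sigma$. For $u\in\cL$ the limit $u_\Sigma:=\lim_{\varepsilon\to0}\mathbf 1_{\Sigma_\varepsilon}u$ exists, because these projections decrease. We say that $u$ \emph{charges} $\Sigma$ if $u_\Sigma\neq0$.

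\begin{lemma}\label{L:walls}
The forms $h_m(\xi)$ charge no wall of level $m$.
\end{lemma}

\begin{proof}
By shifting the sequence $(n_i)_i$ it suffices to treat $v=h_0(\xi)$, and we may assume $k\geq1$. By symmetry we may take $\Sigma=\{l=0\}$, where $l=x_1-b$ with $b\in\frac12\Z$, or $l=x_1-x_2$. Let $X$ be an arbitrarily large box that is symmetric about $\Sigma$, so that $v\in\cB$. Each $Y=L^mX_m$ is symmetric about a wall of the same form, which we again write $\{l=0\}$.

\emph{Step 1: a chain map that leaves the wall.} At a lattice point of $Y$ let $V_i=0$ if the pattern of $Y$ there is symmetric in the $i$-th coordinate, and $V_i=\epsilon_i$ otherwise. Interpolate $V$ multilinearly and put
\[g(x)=x+tV(x)+\tfrac t2e_1,\qquad t=\tfrac1{16N}.\]
Then $g(Y)\subset Y$. To see this, let $x\in Y$ and round those coordinates of $x$ that are within $2t$ of an integer. This gives an interior point of a face $f$, and $x$ and $g(x)$ lie in the open star of $f$. If the pattern at $f$ is not symmetric in a rounded coordinate $i$, then $V_i=\epsilon_i$ on $f$. So $g$ moves $x_i$ in the direction $\epsilon_i$, and monotonicity applies. By symmetry $V$ is tangent to the wall, so $l\circ g=t/2$ there.

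Put $\varepsilon=t/8$ and $r(x)=(\lfloor x_1+1-\varepsilon\rfloor,\lfloor x_2+\varepsilon\rfloor,\dots,\lfloor x_N+\varepsilon\rfloor)$. Fix a large $m_0$, independent of $Y$, and let $\tau$ be a simplex of level $m_0$ in $Y_{m_0}$. Then $g(\tau)$ has diameter less than $\varepsilon$. So the smallest box $e(\tau)$ containing $r(g(\tau))$ is a face of every lattice cube that meets $g(\tau)$. In particular $e(\tau)\subset Y(\tau)$, and $e(\tau)$ increases with $\tau$. Call $\tau$ \emph{near the wall} if it lies within distance $3NL^{-m_0}$ of it. For such $\tau$, the infimum of $x_1$ on $g(\tau)$ exceeds $b$, respectively the supremum of $x_2$ on $g(\tau)$, by more than $2\varepsilon$. Hence $l\geq\frac12$ on $e(\tau)$.

The $D$-skeleton of $e(\tau)$ lies in $Y_{m_0}$ and is acyclic in degrees less than $D$. Let $\kappa$ be an augmentation preserving chain map on $Y_{m_0}$, in degrees at most $D$, with these carriers. Both $\kappa$ and the identity are carried by $\tau\mapsto Y(\tau)_{m_0}$, which is acyclic in degrees less than $D$ by Lemma \ref{L:extension}. So $\kappa$ has bounded norm and range, and $|\kappa^*a-a|_-\leq C|a|$ for coboundaries $a$. If $\tau$ is near the wall, no simplex of $\kappa\tau$ is.

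\emph{Step 2.} The operators $R_m=\Phi_{m+m_0}\kappa^*\Psi_{m+m_0}^*$ are uniformly bounded and have range $CL^{-m}$. By Step 1, Lemma \ref{L:atoms} (ii), (\ref{E:equivalent}) and (\ref{E:weak}) we have $G(R_mv-v)\to0$. So all weak cluster points of $R_mv-v$ lie in $\cN$. Let $\chi\geq0$ be Lipschitz and supported in the interior of $X$. The form $u=\chi v_\Sigma$ is a limit of Lipschitz multiples of $\chi v$, so $u\perp\cN$ by Lemma \ref{L:null}. Therefore
\[\langle v_\Sigma,\chi v_\Sigma\rangle=\langle v,u\rangle=\lim_m\big(\langle R_mv_\Sigma,u\rangle+\langle R_m(v-v_\Sigma),u\rangle\big).\]
The first term equals $(\Psi_{m+m_0}^*v_\Sigma,\kappa\,\Phi_{m+m_0}^*u)$. It vanishes, because $\Psi_{m+m_0}^*v_\Sigma$ and $\Phi_{m+m_0}^*u$ are supported near the wall. The second term is at most $C\|\mathbf 1_{\Sigma_{CL^{-m}}}(v-v_\Sigma)\|\|u\|$, which tends to zero. Hence $\chi v_\Sigma=0$.
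\end{proof}

By Lemma \ref{L:walls} the images of $\Phi_m$ and $\Psi_m$ are contained in $\cH$.

\begin{proposition}\label{P:structure}
Let $1\leq k\leq D$.
\begin{enumerate}
\item[(i)] $\cB=(\cB\cap\cH)\oplus\cN$.
\item[(ii)] $\cH$ is the closed span of the forms $\chi\omega$ with $\chi$ Lipschitz and $\omega\in\cB\cap\cH$. For every $m$ it is also spanned by the generators of level at least $m$. No element of $\cH$ charges a wall of any level.
\item[(iii)] For $B$-bounded correctors, $P\widetilde\Phi_m\widetilde\Psi_m^*P\to P$ in the weak operator topology.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cH_{\geq m}$ be the closed span of the generators of level at least $m$. For $\omega\in\cB$, a weak cluster point of $\Phi_{m}\Psi_{m}^*\omega$ lies in $\cB\cap\bigcap_m\cH_{\geq m}$. By (\ref{E:weak}) it differs from $\omega$ by an element of $\cN$, so it equals $P\omega$. This proves (i), and shows that $\cB\cap\cH\subset\cH_{\geq m}$ for all $m$.

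A generator $\chi h_m(\xi)$ equals $\chi\Phi_ma$, where $a$ is any coboundary whose Whitney form is $\xi$ on the cell in question. Since $\Phi_ma\in\cB\cap\cH$, the first two claims of (ii) follow. A wall of level $m$ is a wall of every higher level, so Lemma \ref{L:walls} gives the third.

By (\ref{E:weak}) the convergence in (iii) holds on $\cB\cap\cH$. It extends to the forms $\chi\omega$ because the commutators tend to zero.
\end{proof}

Now let $X=F_0$. For $\alpha\in\cH^k$ and $\omega\in\cH^{k+1}$ we write $d\alpha=\omega$ if the pair $(\alpha,\omega)$ is represented by a sequence $(\alpha_i,d\alpha_i)_i$.

\begin{theorem}\label{T:complex}
For $0\leq k<D$ this defines a closed, densely defined operator $d$ from $\cH^k$ to $\cH^{k+1}$ with closed range. Its kernel consists of the constants if $k=0$, and equals the range of the preceding operator if $0<k<D$. On $(\ker d)^\perp$ the operator $d^*d$ has compact resolvent. Its $j$-th eigenvalue there is the limit of $(s_k/s_{k+1})^{n_i}\lambda_{k,j}(n_i)$ along the ultrafilter.
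\end{theorem}

\begin{proof}
By Lemma \ref{L:extension} (i), $\cZ^0$ consists of the constants and $\cZ^k=\cB^k$ for $0<k<D$. So $P$ commutes with the projection $Q$ onto $\cZ^\perp$. By Theorem \ref{T:linking} on $L^mF_m$, the operator $G$ is the norm limit of the operators $Q\Phi_mG^{(m)}\Psi_m^*$, where $G^{(m)}$ is a right inverse of the simplicial coboundary. Hence $G$ is compact and takes values in $\cH$.

The relation $d\alpha=\omega$ means that $\omega\in\cB\cap\cH$ and $Q\alpha=G\omega$. Since $G$ is bounded and injective on $\cB\cap\cH$, this is the graph of a closed operator with kernel $\cZ\cap\cH$ and range $\cB\cap\cH$. An element of $\cH$ orthogonal to its domain lies in $\cN_*$, so it vanishes by Lemma \ref{L:null}. By the max-min principle the singular values of $G$ are the limits of those of $G_{n_i}$. They do not change if $G$ is restricted to $\cB\cap\cH$, the orthogonal complement of its kernel.
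\end{proof}

\section{Uniqueness and convergence}\label{S:unique}

The following is our main result.

\begin{theorem}\label{T:main}
Let Assumption \ref{A:main} hold and let $p=2$.
\begin{enumerate}
\item[(i)] The complex (\ref{E:complex}) does not depend on the sequence $(n_i)_i$. More precisely, the identity of $L_2(F,\mu)$ extends uniquely to a unitary isomorphism between any two such complexes that commutes with $d$ and with multiplication by $C(F)$.
\item[(ii)] For $0\leq k\leq D$ the sequence $\sigma_k(n)s_k^{-n}$ has a positive limit.
\item[(iii)] For $0\leq k<D$ and $j\geq1$ the limit (\ref{E:limit}) exists and is the $j$-th positive eigenvalue of $d^*d$ on $\cH^k$. Moreover $\lambda_{k,j}\asymp j^{\,\zeta_k/\dim_HF}$.
\item[(iv)] The complex is self-similar. There are maps $\psi_l^*:\cH^k\to\cH^k$ with $\psi_l^*d\alpha=d\psi_l^*\alpha$ and $\psi_l^*(\chi\alpha)=(\chi\circ\psi_l)\psi_l^*\alpha$, such that $\alpha\mapsto(\rho_k^{1/2}\psi_l^*\alpha)_{l=1}^M$ is unitary from $\cH^k$ onto $(\cH^k)^M$.
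\end{enumerate}
\end{theorem}

The proof rests on a rigidity statement. Let $\cH^{(m)}$ be the space $\cH^k(F_0)$ for the shifted sequence $(n_i-m)_i$. By Proposition \ref{P:structure} (ii), $\cH^k(X)$ is an orthogonal sum of rescaled copies of $\cH^{(m)}$, one for each $m$-cell. Call a bounded operator $A$ on $\cH^k(F_0)$ \emph{invariant} if it commutes with Lipschitz functions and, for every $m$, is the direct sum of copies of a single operator $A_m$ on $\cH^{(m)}$ that commutes with the symmetries of the cube. Since walls are not charged, such an operator also commutes with the indicator functions of chambers.

\begin{proposition}\label{P:rigid}
For $1\leq k\leq D$, every invariant self-adjoint operator is a multiple of the identity.
\end{proposition}

\begin{proof}
It suffices to prove $\|A\|\|A^{-1}\|\leq C$ for all positive invertible invariant $A$, with $C$ independent of $A$. Indeed, we can then add a constant to a given operator so that the bottom of its spectrum is $\varepsilon$, and let $\varepsilon\to0$.

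Fix $m$ and work with the shifted sequence. Let $\cB_{\rm per}$ be the ultraproduct of the spaces of differentials of $\Z^N$-periodic forms, restricted to the unit cube. It is the translation invariant part of $\cB$ on a whole torus. So Proposition \ref{P:structure} (i) gives $P\cB_{\rm per}\subset\cB_{\rm per}$.

Let $h^A(\xi)$ minimize $\langle A_m\,\cdot,\cdot\rangle$ on $h_0(\xi)+(\cB_{\rm per}\cap\cH^{(m)})$. The map $h^A$ is linear and equivariant. The symmetries of the cube preserve only one scalar product on $\Lambda^k$ up to a factor. Hence $\langle A_mh^A(\xi),h^A(\eta)\rangle=t_m\langle\xi,\eta\rangle$ with a number $t_m$, and $C^{-1}\|A^{-1}\|^{-1}\leq t_m\leq C\|A\|$. Put $j^A=t_m^{-1}A_mh^A$. Then $j^A(\xi)$ lies in $\cH^{(m)}$ and is orthogonal to $P\cB_{\rm per}$, hence to $\cB_{\rm per}$. Moreover $\langle j^A(\xi),h_0(\eta)\rangle=\langle\xi,\eta\rangle$.

Represent $h^A(\xi)$ by forms $\xi+d\beta_i$ with periodic $\beta_i$, and $j^A(\xi)$ by periodic cycles. Average over the symmetries, and multiply the cycles by scalars tending to $1$. We obtain correctors and dual correctors that are $B$-bounded, where $B$ depends on $A$ but not on $m$. Let $\Phi_m^A$ and $\Psi_m^A$ be the associated operators. On each chamber of level $m$, the forms in their images agree with a copy of some $h^A(\xi)$ or $j^A(\xi)$. As $A$ commutes with the indicators of chambers, we have in the normalization of $L^mF_m$
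\[\|A^{1/2}\Phi_m^Aa\|^2\leq Ct_m|a|^2,\qquad\|A^{-1/2}\Psi_m^Az\|^2\leq Ct_m^{-1}|z|^2,\]
with $C$ independent of $A$. By Proposition \ref{P:structure} (iii), $A^{1/2}\Phi_m^A\Psi_m^*\to A^{1/2}$ and $\Phi_m(\Psi_m^A)^*A^{-1/2}\to A^{-1/2}$ weakly on $\cH$. Therefore $\|A\|\leq C\liminf_mt_m$ and $\|A^{-1}\|\leq C\liminf_mt_m^{-1}$. Multiplying these bounds finishes the proof.
\end{proof}

We prove Theorem \ref{T:main}.

\begin{proof}
Take two sequences, and mark the objects belonging to the second by a prime. For each polycube put $T_m=\Phi_m'\Psi_m^*:\cL\to\cL'$. These operators are uniformly bounded, have finite rank and range $CL^{-m}$, and satisfy $T_m=P'T_mP$. Let $T$ be their weak limit along a free ultrafilter in $m$. Define $T'$ in the same way with the two sequences exchanged.

\emph{Step 1: $T$ is a multiple of an isometry on $\cH$.} The operator $T$ commutes with Lipschitz functions, hence with indicators of cells. In degree $0$ we have $T_m\mathbf 1=\mathbf 1$, so $T$ is the identity there. Let $k\geq1$ and consider a form supported in the interior of a cell. For large $m$ its image under $T_m$ is determined by the geometry inside that cell, and the rule is equivariant. So $T$ acts by the same equivariant operator on all cells of a given level, in every polycube. Thus $T^*T$ is invariant. By Proposition \ref{P:rigid} it equals $t^2$ for some $t=t(k)\geq0$.

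\emph{Step 2: $T$ is invertible.} Let $X=F_0$, $\omega\in\cB^{k+1}$ and $J'\in(\cZ'^k)^\perp$. By Theorem \ref{T:linking} and (\ref{E:inverse}), both $\lk(T_m\omega,J')$ and $\lk(\omega,T_m^*J')$ differ from $\lk(\Psi_m^*\omega,\Phi_m'^*J')$ by $O(\theta^m)$. Hence
\begin{equation}\label{E:intertwine}
T\cB\subset\cB',\qquad G'T=Q'TG,
\end{equation}
and the same holds for $T'$. Suppose that $T'T=1$ on $\cH^k$ for some $k<D$. Since $T'\cZ'\subset\cZ$, we find
\[GT'T=QT'Q'TG=QT'TG=G\]
on $\cB^{k+1}$. So $T'T=1$ on $\cB^{k+1}\cap\cH$, and by Proposition \ref{P:structure} (ii) on $\cH^{k+1}$. By induction and symmetry, $T'=T^{-1}$ in all degrees.

\emph{Step 3: $t=1$.} Put $u(n)=\sigma_k(n)s_k^{-n}$, and let $U$ and $U'$ be its limits along the two sequences. On a whole torus, (\ref{E:class}) gives $\langle Th_0(\xi),h_0'(\xi)\rangle=\|h_0'(\xi)\|^2$. So $t^2\geq U'/U$. The same argument for $T'$ shows that $t^2=U'/U$.

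For unit cubes $S$ and $S'$ of an arbitrary polycube consider the block $\mathbf 1_ST_m\mathbf 1_{S'}$. For large $m$ it vanishes unless the cubes meet, and it depends only on the configuration near them. So there are finitely many kinds of blocks. Let $P_m$ be projections of finite rank increasing to $P$. Subtract $TP_m$ from the blocks with $S=S'$. Along a subsequence, all blocks are then compact operators that tend to zero in the weak operator topology, hence weakly in the Banach space of compact operators. Let $\varepsilon>0$. By Mazur's lemma, one finite convex combination over $m$ makes all their norms less than $\varepsilon$.

Norms in the ultraproduct are limits of norms. So there is an index $i$ such that the corresponding convex combination, acting from forms on $X_{n_i}$ to forms on $X_{n_i'}$, has norm at most $t+C\varepsilon$ for \emph{every} polycube $X$. By (\ref{E:class}) it preserves the class of $\xi$. Apply it to the optimal corrector of level $n_i+r$, on the polycube $L^r\mathbb T_r$ with $\mathbb T$ a whole torus. This gives
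\[u(n_i'+r)\leq(t+C\varepsilon)^2\,u(n_i+r)\qquad\text{for all }r\geq0.\]
If $t+C\varepsilon<1$, iteration of this inequality contradicts $u\asymp1$. Hence $t\geq1$, and by symmetry $t=1$. Thus $U=U'$ for any two sequences, which proves (ii).

Now $T$ is unitary and maps $\cZ\cap\cH$ onto $\cZ'\cap\cH'$ in degrees less than $D$. So (\ref{E:intertwine}) says that it commutes with $d$. Uniqueness follows from Proposition \ref{P:structure} (ii) by induction on the degree. This proves (i). The limits in Theorem \ref{T:complex} are therefore the same for all sequences, and together with (\ref{E:Weyl}) this gives (iii). For (iv), restrict representing sequences to the $1$-cells and identify $\cH^{(1)}$ with $\cH$ by (i).
\end{proof}

\begin{remark}
The proof gives no rate of convergence, and for $p\neq2$ we have proved only the estimates of Sections \ref{S:correctors} and \ref{S:atoms}. Nothing is claimed above degree $D$. For the planar carpet and for the Menger sponge in $\R^3$ we have $D=1$, and the theorem reduces to known results. For $N\geq3$, Assumption \ref{A:main} with $D=1$ is somewhat stronger than the definition of a generalized carpet in \cite{BBKT}.
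\end{remark}

\section{Applications to vector analysis}\label{S:appl}

We first identify the beginning of the complex. Let $\Gamma$ denote the energy measures of a regular Dirichlet form. The space of $1$-forms of \cite{CS03,HRT} is the Hilbert space spanned by the symbols $g\,\partial f$, with $\langle g\,\partial f,g'\partial f'\rangle=\int gg'\,d\Gamma(f,f')$.

\begin{corollary}\label{C:CS}
The form $\mathcal E(f)=\|df\|^2$ on $L_2(F,\mu)$ is a constant multiple of the Barlow--Bass Dirichlet form. The map $g\,\partial f\mapsto g\,df$ extends to a unitary operator from its space of $1$-forms onto $\cH^1$.
\end{corollary}

\begin{proof}
By \cite[Theorems 1.3 and 1.4]{CC} the forms $s_1^{-n}\int_{F_n}|\nabla f|^2dx$, on $L_2$ of the normalized Lebesgue measure, converge in the sense of Mosco to a multiple of the Barlow--Bass form. Along the ultrafilter their Mosco limit is $\mathcal E$. Indeed, recovery sequences exist by the definition of $d$. Conversely, if $(f_i,df_i)_i$ is bounded with class $(f,\omega)$, then $Qf=G\omega$. So $f\in\cH^0$ and $df=P\omega$, whence $\mathcal E(f)\leq\|\omega\|^2$.

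By Theorem \ref{T:main} (iv) and the definition of energy measures, $\Gamma(f)$ is a sum of measures on the $m$-cells $S$ with total masses $\|\mathbf 1_Sdf\|^2$. Letting $m\to\infty$ gives $\int g\,d\Gamma(f)=\langle g\,df,df\rangle$ for continuous $g$. So the map is isometric. It is onto by Proposition \ref{P:structure} (ii).
\end{proof}

For $D\geq2$ the vector fields of \cite{HRT} therefore have a closed, densely defined, self-similar curl $d:\cH^1\to\cH^2$. Its kernel consists exactly of the gradients. For $0<k<D$ we have the Hodge decomposition $\cH^k=\operatorname{im}d\oplus\operatorname{im}d^*$, and $dd^*+d^*d$ has compact resolvent on $\cH^k$.

\emph{Quasilinear equations.} Let $k<D$ and let $a:\cH^{k+1}\to\cH^{k+1}$ be Lipschitz and strongly monotone. By Theorem \ref{T:complex}, $\|d\alpha\|$ is a Hilbert norm on $\dom d\cap(\ker d)^\perp$ that dominates $\|\alpha\|$. So for every $f\perp\ker d$ the Browder--Minty theorem gives a unique weak solution $\alpha$ of
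\[d^*a(d\alpha)=f\]
in this space. For $k=0$ this is the equation in divergence form studied in \cite{HRT}. For $k=1$ it is the equation of nonlinear magnetostatics.

\emph{Maxwell's equations.} Let $N=3$ and $D=2$. The numbers $\lambda_{1,j}(n)^{1/2}$ are the resonant frequencies of the cavity $F_n$ with perfectly conducting walls. By Theorem \ref{T:main} each of them is asymptotic to $(s_2/s_1)^{n/2}\lambda_{1,j}^{1/2}$. The following examples show that the exponent $\zeta_1$ governing these frequencies is in general not the walk dimension $\zeta_0$ of Brownian motion.

\begin{examples}
Consider the Menger compacta of Examples \ref{Ex:Menger} (i) and put
\[v_k=L^{k-N}\sum_{i=0}^{D-k}\binom{N-k}{i}(L-2)^i2^{N-k-i}.\]
Let $A\subset[0,1]^{N-k}$ be the $n$-th stage of the same construction with $N-k$ and $D-k$ in place of $N$ and $D$. It has volume $v_k^n$, and $[0,1]^k\times A\subset F_n$. Pairing with the cycle $\mathbf 1_{[0,1]^k\times A}\,dx_1\wedge\dots\wedge dx_k$ gives $\sigma_k(n)\geq v_k^n$. Next let $\varphi$ be the uniform probability density on the set of points of $[0,1]$ whose first $n$ digits in base $L$ differ from $0$ and $L-1$. The competitor $\varphi(x_1)\cdots\varphi(x_k)\,dx_1\wedge\dots\wedge dx_k$ gives $\sigma_k(n)\leq(L/(L-2))^{kn}v_k^n$. Hence
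\[v_k\leq s_k\leq\Big(\frac L{L-2}\Big)^kv_k,\qquad\lim_{L\to\infty}\frac{s_k}{s_{k+1}}=\frac{N-k}{D-k}.\]
The last expression exceeds $1$ and increases strictly with $k$. So for all sufficiently large $L$,
\[2<\zeta_0<\zeta_1<\dots<\zeta_{D-1}.\]
\end{examples}

\end{document}
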